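# The sharp generic bound for common preperiodic points of rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Zariski-general pair of rational maps of degrees $d,e\ge 2$ has at most $2d+2e-1$ common preperiodic points, and that this is optimal. For $d=e$ this is the bound $4d-1$ conjectured by DeMarco and Mavraki. The main step is a relative Bogomolov theorem for marked points of non-exceptional rational maps over a base of any dimension.

## 1. Introduction

DeMarco and Mavraki [DM1, Theorem 1.1] proved that $|\mathrm{Preper}(f)\cap\mathrm{Preper}(g)|$ is bounded by some constant $B_d$ on a dense Zariski open subset of $\mathrm{Rat}_d\times\mathrm{Rat}_d$. Gauthier [Ga] extended this to distinct degrees. A uniform bound for all pairs with $\mathrm{Preper}(f)\neq\mathrm{Preper}(g)$, conjectured in [DKY], was recently proved by Gong–Yap [GY] for polynomials, and by Ji–Yap [JY] and DeMarco–Mavraki [DM3] in general.

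These theorems do not give explicit constants. A bound valid for all such pairs must grow at least like $d^2$ [DH]. For general pairs, DeMarco and Mavraki showed that $B_d\ge 4d-1$ and conjectured that one can take $B_d=4d-1$ [DM1, Conjecture 1.3]. We prove this conjecture. To my knowledge, no explicit value of $B_d$ was previously known in any degree.

Write $\hat h_f$ for the canonical height. A map is *exceptional* if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Lattès map. Varieties are irreducible and quasi-projective, and $\overline{\mathbb Q}\subset\mathbb C$.

**Theorem A.** *Let $d,e\geq2$, $X=\mathrm{Rat}_d\times\mathrm{Rat}_e$ and $B=2d+2e-1$. There are $\varepsilon>0$ and a dense Zariski open set $U\subset X$, defined over $\overline{\mathbb Q}$, such that:*

1. *$|\mathrm{Preper}(f)\cap\mathrm{Preper}(g)|\le B$ for all $(f,g)\in U(\mathbb C)$;*
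2. *for all $(f,g)\in U(\overline{\mathbb Q})$, at most $B$ points $x\in\mathbb P^1(\overline{\mathbb Q})$ satisfy $\hat h_f(x)+\hat h_g(x)<\varepsilon$;*
3. *equality holds in (1) on a Zariski dense subset of $X$.*

*The same holds, with $B=\dim X-3$, for every subvariety $X\subset\mathrm{Rat}_d\times\mathrm{Rat}_e$ over $\overline{\mathbb Q}$ that is stable under conjugating $f$ and $g$ separately and whose generic $f$ and $g$ are non-exceptional.*

For example, if $f,g\in\overline{\mathbb Q}(z)$ are non-exceptional, a Zariski-general Möbius transformation sends at most three preperiodic points of $f$ to preperiodic points of $g$. The proof does not make $U$ or $\varepsilon$ explicit.

The results of [DM1, DM3] show that tuples of $4d$ common preperiodic points are not dense in the full fibre power over the parameter space. For Theorem A we must exclude density in every dominant subvariety off the diagonals, including multisections. This requires a theorem about marked points.

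A *relation* between rational maps $f,g$ of degree at least $2$ is an irreducible curve in $\mathbb P^1\times\mathbb P^1$, neither vertical nor horizontal, that is preperiodic under $(f^p,g^q)$ for some $p,q\geq1$. We call $(f,a)$ and $(g,b)$ *related* if $(a,b)$ lies on a relation.

From now on, a *pair* $(f,a)$ on a variety $Z$ consists of morphisms $f:Z\to\mathrm{Rat}_d$, with $d\ge2$, and $a:Z\to\mathbb P^1$. Finitely many pairs $(f_i,a_i)_{i\in I}$, of arbitrary degrees, are *independent* if, over the algebraic closure of the function field of $Z$, no $f_i$ is exceptional, no $a_i$ is preperiodic for $f_i$, and no two of the pairs are related. Over $\overline{\mathbb Q}$, put
$$h_I(s)=\sum_{i\in I}\hat h_{f_{i,s}}(a_i(s)).$$

**Theorem B.** *Let $(f_i,a_i)_{i\in I}$ be independent pairs on a complex variety $Z$, with $|I|>\dim Z$.*

1. *If everything is defined over $\overline{\mathbb Q}$, then $\{s\in Z(\overline{\mathbb Q}):h_I(s)<\varepsilon\}$ is not Zariski dense for some $\varepsilon>0$.*
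2. *The set of $s\in Z(\mathbb C)$ at which all $a_i(s)$ are preperiodic is not Zariski dense.*

Part (2) is predicted by the conjectures in [De, DM2]. Known cases include constant maps [GNY, MSW], polynomials over a curve [FG], critical points over a curve [JX], and fibre powers of positive-dimensional subvarieties [MS, DM3]. Since exceptional maps are postcritically finite, part (2) gives the implication "density implies relations" of the dynamical André–Oort conjecture [BD, De] in every dimension.

**Corollary.** *If an algebraic family of rational maps over $Z$ has a Zariski dense set of postcritically finite parameters, then among any $\dim Z+1$ marked critical points, either one is persistently preperiodic or two are related.*

**Method.** Equidistribution makes two bifurcation measures proportional. We restrict this identity to a disc and rescale at a transcendental parameter where one marked point lands in a hyperbolic set *without periodic points*. This forces an exact relation, with no hypothesis on the orbit of the other point (§§3–4). In §5 we show that the measures involved are nonzero. A ping-pong argument, modelled on Klein's combination theorem, then deduces Theorem A from Theorem B (§7).

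Rescaling between parameter space and dynamical space goes back to Tan Lei and was applied to bifurcation measures in [BE, FG]. Its combination with Levin's finiteness theorem is inspired by Ji–Xie [JX].

## 2. Tools

### Relations

We use three elementary facts.

**(R1)** If $f,g$ are defined over an algebraically closed field $k$, so is every relation $\Gamma$ between them. Indeed, let $(x,y)\in\Gamma$ with $x$ preperiodic. Its orbit under $(f^p,g^q)$ lies in finitely many vertical lines and in finitely many non-vertical curves, so $y$ is preperiodic. Thus $\Gamma$ has infinitely many $k$-points.

**(R2)** The components of the preimage of a relation under $(f^n,g^m)$ are relations, since this map commutes with $(f^p,g^q)$. So if $(f^\ell,f^n(a))$ and $(g,g^m(b))$ are related, so are $(f,a)$ and $(g,b)$.

**(R3)** If a relation exists, then $\deg f$ and $\deg g$ are multiplicatively dependent. To see this, compute the degree of the return map of a periodic curve using each projection.

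For $Z$ defined over $\overline{\mathbb Q}$, a point of $Z(\mathbb C)$ is *generic* if it lies in no proper closed subvariety defined over $\overline{\mathbb Q}$. Such a point embeds $\overline{\mathbb Q}(Z)$ in $\mathbb C$. Being exceptional, preperiodic or related can therefore be tested at any one generic point.

### Currents

A *product* means a wedge product, possibly empty, of closed positive $(1,1)$-currents with continuous local potentials. Products are pulled back and restricted factor by factor, using the potentials. By Bedford–Taylor theory, they give no mass to proper analytic subsets and are continuous under locally uniform convergence of potentials.

We also consider holomorphic pairs $(f,a)$ on a complex manifold $W$. Write $a^{(n)}(s)=f_s^n(a(s))$. The Green current on $W\times\mathbb P^1$ is $\hat T_f=\omega_{FS}+dd^cG_f$, with $G_f$ continuous. Its slices are the measures of maximal entropy $\mu_{f_s}$. The bifurcation current $T=T_{f,a}=(\mathrm{id},a)^*\hat T_f$ satisfies
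$$(\mathrm{id},a^{(n)})^*\hat T_f=d^nT,\qquad T\wedge T=0. \tag{2.1}$$
For pairs indexed by $I$, put $T_J=\bigwedge_{j\in J}T_j$ and $\hat\jmath=I\setminus\{j\}$.

### Results used

**(L)** Levin [Le]; see [DFG, Theorem 2.1]. Let $f$ be non-exceptional and let $V$ be a disc meeting its Julia set. If holomorphic maps $\phi_n:V\to\mathbb P^1$ converge to the identity and satisfy $\phi_n^*\mu_f=c_n\mu_f$ with $c_n>0$, then $\phi_n=\mathrm{id}$ for large $n$.

**(DFG)** Dujardin–Favre–Gauthier [DFG, first main theorem]. Let $f,g$ be non-exceptional, let $V$ be a disc meeting the Julia set of $f$, and let $\tau:V\to\mathbb P^1$ be holomorphic with $\tau^*\mu_g=c\mu_f$, $c>0$. If $\tau$ sends some repelling periodic point of $f$ to a preperiodic point of $g$, then its graph lies in a relation.

**(D)** DeMarco [De]; see [DM1, §2.6]. If an algebraic pair on a smooth complex variety has $T=0$, then either $a$ is persistently preperiodic or all $(f_s,a(s))$ are conjugate.

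**(E)** Yuan–Zhang [YZ, Theorems 5.3.3, 5.4.3, 6.1.1 and Lemma 5.4.4]. Consider pairs on a smooth $N$-dimensional variety $Z$, all defined over a sufficiently large number field $K$. Let $t_i$ be positive integers with $\mu=(\sum t_iT_i)^N\ne0$. Suppose that $s_n\in Z(\overline{\mathbb Q})$ eventually leaves every proper closed subvariety and that $h_I(s_n)\to0$. Then the Galois orbits of $s_n$ over $K$ equidistribute to $\mu/\mu(Z(\mathbb C))$.

**(I)** Yuan–Zhang [YZ, Theorem 6.1.1 and Lemma 5.4.4]; see also [GV]. Let $M\subset\mathbb A^r$ be a smooth closed subvariety over $\overline{\mathbb Q}$. Let $\omega$ be the Fubini–Study form of $\mathbb P^r$ and $H$ the hyperplane at infinity. Call a current on $M$ *admissible* if it is a sum of bifurcation currents of pairs and of pullbacks of Fubini–Study forms by morphisms to projective spaces, all defined over $\overline{\mathbb Q}$.

Given finitely many admissible currents, there is a tower of smooth projective compactifications $X_n$ of $M$ mapping to $\mathbb P^r$, with the following properties. Each of the currents $A$ has associated nef $\mathbb Q$-divisors $A_n$ on $X_n$ such that, omitting pullbacks,
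$$-\epsilon_nH\le A_m-A_n\le\epsilon_nH\qquad(m\ge n),$$
for rational numbers $\epsilon_n\to0$. For every smooth closed $p$-dimensional subvariety $Y\subset M$ over $\overline{\mathbb Q}$,
$$\int_YA^{1}\wedge\dots\wedge A^{p}=\lim_n\ A^{1}_n\cdots A^{p}_n\cdot\overline Y<\infty .$$
For $A=T_{f,a}$, the divisor $A_n$ represents $d^{-n}(a^{(n)})^*\mathcal O(1)$. For $A=\omega$, it is $H$.

## 3. Leaves

A *repeller* for a holomorphic family $f$ over $W$ consists of an integer $\ell\geq1$, a disc $D\subset\mathbb C$, and holomorphic maps $\psi_0,\psi_1:W\times D\to D$. We require that their images lie in disjoint compact subsets of $D$, that $f_s^\ell(\psi_i(s,z))=z$, and that for some $\lambda>0$,
$$\lambda|z-z'|\le|\psi_i(s,z)-\psi_i(s,z')|\le\tfrac12|z-z'|.$$

Repellers exist near every parameter. Take a repelling periodic point $p\in\mathbb C$ that lies on no forward critical orbit, a small disc $D$ about $p$, and a preimage $p'\in D\setminus\{p\}$ of $p$ under an iterate fixing $p$. Use the inverse branches of a suitable high iterate that send $p$ to $p$ and to $p'$. These persist under perturbation.

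For $\xi\in\Sigma=\{0,1\}^{\mathbb N}$ put
$$\psi_{\xi,n}(s,\cdot)=\psi_{\xi(1)}(s,\cdot)\circ\dots\circ\psi_{\xi(n)}(s,\cdot),\qquad p_\xi(s)=\lim_n\psi_{\xi,n}(s,z).$$
The function $p_\xi$ is holomorphic, and $p_\xi(s)$ lies in the Julia set of $f_s$. The map $\xi\mapsto p_\xi(s)$ conjugates the shift to $f_s^\ell$ on its image. If $\xi$ and $\xi'$ first differ at place $n$, then
$$C^{-1}\lambda^n\le|p_\xi-p_{\xi'}|\le C2^{-n}. \tag{3.1}$$

Given pairs $(f_j,a_j)_{j\in J}$ on $W$, a *$J$-leaf* is a nonempty connected local submanifold defined by equations
$$a_j^{(n_j)}(s)-p^j_{\xi_j}(s)=0\qquad(j\in J) \tag{3.2}$$
with independent differentials, where $p^j$ comes from a repeller of $f_j$. Its *code* is $\xi=(\xi_j)$. We shrink leaves freely.

Use the left sides of (3.2) as coordinates $w$, and complete them to coordinates $(t,w)$. By (3.1), every code $\eta$ close to $\xi$ defines a *nearby leaf* $Y_\eta$. It is a graph over the $t$-coordinates and depends continuously on $\eta$.

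A leaf is *periodic* if every $\xi_j$ is periodic. In that case $p^j_{\xi_j}$ is a repelling periodic point, of period $q_j$ say, and so a simple root of $f_j^{q_j}(z)=z$. Hence the $j$-th equation (3.2) is locally equivalent to
$$a_j^{(n_j+q_j)}=a_j^{(n_j)}. \tag{3.3}$$
Periodic codes are dense.

The first lemma is in the spirit of [Du]. The removal of tangencies follows [BLS, Lemma 6.4].

**Lemma 3.1.** *If $R$ is a product and $R\wedge T_J\neq0$, there is a $J$-leaf $Y$ with $R|_Y\ne0$.*

*Proof.* Shrink $W$ to a ball about a point of the support, over which every $f_j$ has a repeller. By restricting to successive leaves, it suffices to treat one pair with a given repeller.

Let $\nu$ be the uniform Bernoulli measure on $\Sigma$. By (3.1), $\nu\{\xi:|z-p_\xi(s)|<r\}=O(r^\alpha)$ uniformly, for some $\alpha>0$. So
$$v(s,z)=\int\log\frac{|z-p_\xi(s)|}{\sqrt{1+|z|^2}}\,d\nu(\xi)$$
is continuous on $W\times\mathbb P^1$. Put
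$$S_n=(\mathrm{id},a^{(n)})^*(\omega_{FS}+dd^cv)=\int[E_{n,\xi}]\,d\nu(\xi),$$
where $E_{n,\xi}$ is the divisor $\{a^{(n)}=p_\xi\}$, defined for all but at most one $\xi$.

By (2.1), $d^{-n}S_n\to T$ with locally uniform convergence of potentials. Hence $R\wedge S_n\neq0$ for some $n$. By Fubini, $R\wedge[E_{n,\xi}]\ne0$ for some $\xi$. This current gives no mass to the singular locus of the reduced divisor, as one sees on a resolution. So there are coordinates $(t,w)$ on a polydisc in which $a^{(n)}-p_\xi=w^m$ and $R|_{\{w=0\}}\neq0$.

Let $\eta\to\xi$ with $\eta\ne\xi$. By (3.1), $p_\eta-p_\xi=u^m$, where $u$ is holomorphic, nowhere zero, and tends uniformly to $0$. On a slightly smaller polydisc, $a^{(n)}-p_\eta=w^m-u^m$ vanishes simply along $Y=\{w=u(t,w)\}$. This is a graph converging to $\{w=0\}$. For $\eta$ close to $\xi$, it is therefore a leaf with $R|_Y\ne0$. ∎

**Rescaling.** Let $Y=\{w=0\}$ be a leaf of a single pair, in coordinates $(t,w)$ with $w=a^{(n_0)}-p_\xi$. For $z\in D$ consider the equation
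$$a^{(n_0)}(t,w)=\psi_{\xi,n}((t,w),z). \tag{3.4}$$
It reads $w=\psi_{\xi,n}-p_\xi$, whose right side is $O(2^{-n})$. For large $n$, Rouché's theorem gives a unique solution $w=w_n(t,z)$. It is holomorphic and tends uniformly to $0$.

The map $\Phi_n(t,z)=(t,w_n(t,z))$ satisfies $a^{(n_0+n\ell)}\circ\Phi_n=z$. It is thus injective, and so biholomorphic onto its image. By (2.1),
$$d^{n_0+n\ell}\,\Phi_n^*T=(\Phi_n,z)^*\hat T_f\ \longrightarrow\ \hat T_f|_{Y\times D}, \tag{3.5}$$
with locally uniform convergence of potentials.

**Lemma 3.2.** *Let $R,R'$ be products of the same degree, let $c\ge0$, and let $Y$ be a $J$-leaf. If $R\wedge T_J=cR'\wedge T_J$, then $R|_Y=cR'|_Y$. In particular, $R|_Y\ne0$ implies $R\wedge T_J\ne0$.*

*Proof.* By induction we may assume $|J|=1$. Put $P=R|_Y-cR'|_Y$. Pull back the identity by $\Phi_n$, multiply by $d^{n_0+n\ell}$, and let $n\to\infty$. Since $\Phi_n(t,z)\to(t,0)$, (3.5) gives $\mathrm{pr}_Y^*P\wedge\hat T_f=0$ on $Y\times D$.

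Let $\chi\ge0$ be a test function on $D$ equal to $1$ on the images of $\psi_0$ and $\psi_1$. Let $\phi$ be a test form on $Y$. Pairing with $\chi\phi$ and using Fubini gives
$$\int_Y\Big(\int\chi\,d\mu_{f_t}\Big)\,\phi\wedge P=0.$$
The inner integral is a positive continuous function of $t$, and $P$ has measure coefficients. Hence $P=0$. ∎

**Lemma 3.3.** *Let $W$ be connected and let $Y$ be a $J$-leaf with code $\xi$.*

1. *Suppose $\dim W=|J|$, so that leaves are points. Let $\Xi_j\subset\Sigma$ be nonempty compact sets without isolated points, sufficiently close to $\xi_j$. Then $E=\{Y_\eta:\eta\in\prod\Xi_j\}$ lies in no countable union of proper analytic subsets of $W$.*
2. *In any dimension, the union of the periodic nearby leaves lies in no proper analytic subset of $W$.*

*Proof.* (1) Suppose otherwise. By Baire's theorem, after replacing the $\Xi_j$ by nonempty clopen subsets, $E$ lies in the zero set of a nonzero holomorphic function $F$ on a ball.

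Fix $s\in E$ and $j\in J$. Varying only $\eta_j$ gives points of $E\setminus\{s\}$ that accumulate at $s$ along the smooth curve defined by the other equations. So $F$ vanishes on this curve near $s$. The tangents of these $|J|$ curves span $T_sW$, so all first derivatives of $F$ vanish on $E$. Repeating the argument, all derivatives of $F$ vanish on $E$, a contradiction.

(2) An analytic set containing the periodic nearby leaves contains all nearby leaves. By (1) it contains each transversal $\{t=\text{const}\}$, and hence an open set. ∎

## 4. Proportional measures force a relation

Call $\xi\in\Sigma$ *aperiodic* if the closure of its orbit under the shift contains no periodic sequence.

**Proposition 4.1.** *Let $(f,a)$ and $(g,b)$ be holomorphic pairs on a disc, with $T_{g,b}=cT_{f,a}$ and $c>0$. Suppose that $\{0\}$ is a leaf of $(f,a)$ with aperiodic code $\xi$, and that $F=f_0$ and $G=g_0$ are non-exceptional. Then $(F,a(0))$ and $(G,b(0))$ are related.*

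*Proof.* By (R2) we may replace $(f,a)$ by $(f^\ell,a^{(n_0)})$, changing $c$. So assume $\ell=1$ and $n_0=0$. Let $w_n(z)$, for $z\in D$, be the solution of (3.4).

Put $d=\deg f$ and $e=\deg g$, and define $m_n$ by $e^{m_n}\le d^n<e^{m_n+1}$. The integers $q_n=m_{n+1}-m_n$ are nonnegative and bounded. Set
$$\sigma_n=b^{(m_n)}\circ w_n:D\to\mathbb P^1 .$$
By (2.1) and (3.5),
$$(w_n,\sigma_n)^*\hat T_g=\kappa_n\,(w_n,\mathrm{id})^*\hat T_f,\qquad \kappa_n=ce^{m_n}d^{-n}\in[c/e,c]. \tag{4.1}$$

*Step 1: the sequence $(\sigma_n)$ is normal.* We argue as in [DFG, Lemma 2.3]. If it is not, Zalcman's lemma gives a subsequence, points $z_n\to z_*\in D$ and radii $r_n\to0$ such that $\sigma_n(z_n+r_n\zeta)$ converges to a nonconstant map $\varphi:\mathbb C\to\mathbb P^1$.

Pull back (4.1) by $\zeta\mapsto z_n+r_n\zeta$. The left side tends to $\varphi^*\mu_G$, which is nonzero by Picard's theorem. The right side tends to $0$, because $\hat T_f$ has a continuous potential at $(0,z_*)$. This is a contradiction.

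*Step 2: the set $\mathcal F$ of limits of subsequences is finite.* By (4.1), each $\tau\in\mathcal F$ satisfies $\tau^*\mu_G=\kappa\mu_F$ on $D$ for some $\kappa>0$. In particular $\tau$ is nonconstant.

The set $\mathcal F$ is compact. If it were infinite, it would contain distinct maps $\rho_j$ converging to some $\tau\in\mathcal F$. Near a point of the Julia set of $F$ where $\tau'\neq0$, the maps $\tau^{-1}\circ\rho_j$ would contradict (L).

Choose $\tau_n\in\mathcal F$ with $\mathrm{dist}(\sigma_n,\tau_n)\to0$ locally uniformly.

*Step 3: a functional equation.* Let $w=w_{n+1}(z)$ and $z'=\psi_{\xi(n+1)}(w,z)$. Uniqueness in (3.4) gives $w=w_n(z')$. Therefore $\sigma_{n+1}(z)=g_w^{q_n}(\sigma_n(z'))$. It follows that the distance between the two sides of
$$\tau_{n+1}=G^{q_n}\circ\tau_n\circ\psi_{\xi(n+1)}(0,\cdot) \tag{4.2}$$
tends to $0$. Both sides range over finite sets of maps, so (4.2) holds exactly for all large $n$. Iterating it gives
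$$\tau_{n+r}=G^{m_{n+r}-m_n}\circ\tau_n\circ\Psi_{n,r}, \tag{4.3}$$
where $\Psi_{n,r}=\psi_{\xi(n+1)}(0,\cdot)\circ\dots\circ\psi_{\xi(n+r)}(0,\cdot)$.

Since $\mathcal F$ is finite, for each large $n$ there are arbitrarily large $r$ with $\tau_{n+r}=\tau_n$. The fixed point of $\Psi_{n,r}$ is a repelling periodic point of $F$. By (4.3), $\tau_n$ sends it to a periodic point of $G$. By (DFG), the graph of $\tau_n$ lies in a relation.

*Step 4: the $\tau_n$ are uniformly noncritical along the orbit.* Put $x_n=F^n(a(0))$. The closure $K$ of $\{x_n\}$ is a compact $F$-invariant subset of $D$. It contains no periodic point, because $\xi$ is aperiodic. We claim that the spherical derivatives $\|\tau_n'(x_n)\|$ are bounded away from $0$ for large $n$.

Let $C\subset K$ be the finite set of points that are critical for some member of $\mathcal F$. If the claim fails, pass to a subsequence along which $\|\tau_n'(x_n)\|\to0$ and $x_n\to x\in K$. We may also assume that $\tau_{n+i}$, $q_{n+i}$ and $\xi(n+i+1)$ do not depend on $n$ for $0\le i\le|C|$.

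Then $\tau_n'(x)=0$, and $\psi_{\xi(n+i+1)}(0,F^{i+1}x)=F^ix$. By (4.2) and the chain rule, $\tau_{n+i}'(F^ix)=0$ for $0\le i\le|C|$. So $x,Fx,\dots,F^{|C|}x$ all lie in $C$, and two of them coincide. This gives a periodic point in $K$, a contradiction.

*Step 5: the orbit lies on the relation.* Since $w_n(x_n)=0$, we have
$$y_n:=G^{m_n}(b(0))=\sigma_n(x_n).$$
Put $y_n'=\tau_n(x_n)$. Then $\mathrm{dist}(y_n,y_n')\to0$. For large $n$, the map $G^{m_{n+r}-m_n}$ sends $y_n$ to $y_{n+r}$ and, by (4.3), sends $y'_n$ to $y'_{n+r}$.

Differentiate (4.3) at $x_{n+r}$. We have $|\Psi_{n,r}'|\le2^{-r}$, and the numbers $\|\tau_n'(x_n)\|$ are bounded above and away from $0$. So we can fix $r$ such that $G^{m_{n+r}-m_n}$ has spherical derivative at least $3$ at $y_n'$ for all large $n$. Only finitely many iterates of $G$ occur here. Hence
$$\mathrm{dist}(y_{n+r},y'_{n+r})\ge2\,\mathrm{dist}(y_n,y_n')$$
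for all large $n$. These distances tend to $0$, so they vanish for large $n$.

Thus $(F^n(a(0)),G^{m_n}(b(0)))$ lies on the graph of $\tau_n$, and so on a relation. Now apply (R2). ∎

**Proposition 4.2.** *Let $Z$ be a smooth variety of dimension $N\ge1$ with pairs indexed by $I=\{0,\dots,N\}$, all over $\overline{\mathbb Q}$. Suppose that $f_0$ and $f_1$ are generically non-exceptional, that $T_{\hat0}\ne0$ and $T_{\hat1}\neq0$, and that $\{h_I<\varepsilon\}$ is Zariski dense for every $\varepsilon>0$. Then the pairs $0$ and $1$ are related.*

*Proof.* There are countably many subvarieties over $\overline{\mathbb Q}$, so there is a sequence as in (E). Since $T_i\wedge T_i=0$,
$$\Big(\sum t_iT_i\Big)^N=N!\,t_0\cdots t_N\sum_jt_j^{-1}T_{\hat\jmath}.$$
By (E), these measures are proportional for all choices of positive integers $t_i$. Varying one $t_j$ at a time shows that all $T_{\hat\jmath}$ are multiples of one measure. Thus, with $J=\{2,\dots,N\}$,
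$$T_0\wedge T_J=c\,T_1\wedge T_J,\qquad c>0 .$$

By Lemma 3.1 there is a $\{1,\dots,N\}$-leaf, with code $\xi$. Fix an infinite minimal subshift of $\Sigma$, for example the Thue–Morse subshift. Let $\Xi_j$ consist of the sequences formed by a fixed long initial word of $\xi_j$ followed by an element of this subshift. Each $\Xi_j$ is a Cantor set of aperiodic sequences.

By Lemma 3.3(1), some nearby leaf $s=Y_\eta$ with $\eta\in\prod\Xi_j$ is a generic point of $Z$. The equations with indices in $J$ define a disc $\Delta$ through $s$, which is a $J$-leaf. By Lemma 3.2, $T_0|_\Delta=cT_1|_\Delta$. Within $\Delta$, the point $s$ is a leaf of the pair $1$ with aperiodic code. By Proposition 4.1, the pairs $0$ and $1$ are related at the generic point $s$. ∎

## 5. Non-vanishing of bifurcation currents

Let $(f_i,a_i)_{i\in I}$ be independent pairs on a smooth variety $Z$ over $\overline{\mathbb Q}$. After shrinking $Z$, the points $a_i,a_i^{(1)},a_i^{(2)}$ are distinct. We *normalize* each pair by conjugating them to $0,1,\infty$. This changes neither currents nor heights. Two normalized pairs are conjugate only if they are equal.

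For $J\subset I$, let $Z_J$ be the closure of the image of $(f_j)_{j\in J}:Z\to\prod_{j\in J}\mathrm{Rat}_{d_j}$, and put $\delta(J)=\dim Z_J$. The pairs indexed by $J$ are pulled back from independent pairs on $Z_J$. By generic smoothness, and because products give no mass to proper subvarieties, $T_J$ is nonzero on $Z$ if and only if it is nonzero on the smooth locus of $Z_J$.

**Theorem 5.1.** *For independent pairs, $T_I\ne0$ if and only if $\delta(J)\ge|J|$ for every $J\subset I$.*

For fibre powers of positive-dimensional subvarieties, a non-vanishing criterion is proved by other methods in [DM3]. We need two lemmas, both in the setting of (I).

**Lemma 5.2.** *Consider pairs on $M$ indexed by $I=\{0,\dots,k\}$, where $1\le k<N=\dim M$. Suppose that $T_I=0$, $T_{\hat0}\neq0$ and $T_{\hat1}\ne0$. Then, for admissible $\theta$, we have $\theta\wedge T_{\hat0}\ne0$ if and only if $\theta\wedge T_{\hat1}\neq0$.*

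*Proof.* On the real vector space with basis $T_0,T_1,\omega,\theta$, consider the form
$$Q(A,B)=\int_MA\wedge B\wedge T_2\wedge\dots\wedge T_k\wedge\omega^{N-k-1}.$$
By (I) and the Hodge index theorem, $Q$ is a limit of forms with at most one positive eigenvalue. Since $Q(\omega,\omega)>0$, it is negative semidefinite on $\omega^\perp$.

Both $Q(T_0,\omega)$ and $Q(T_1,\omega)$ are positive, so $P=T_0-cT_1$ lies in $\omega^\perp$ for some $c>0$. Also $Q(P,P)=0$. Hence $P$ lies in the kernel of $Q$, and $Q(T_0,\theta)=cQ(T_1,\theta)$. ∎

**Lemma 5.3.** *Let $N=\dim M\geq2$, and let $Y\subset M$ be a smooth closed irreducible hypersurface over $\overline{\mathbb Q}$. Let $S_0,\dots,S_{N-1}$ be admissible currents with $S_i\wedge S_i=0$. Suppose that*
$$S_1|_Y=0,\qquad S_1\wedge\dots\wedge S_{N-1}\ne0,\qquad S_0\wedge\dots\wedge S_{N-1}=0 .$$
*Then $R=S_0\wedge S_2\wedge\dots\wedge S_{N-1}$ restricts to zero on $Y$.*

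*Proof.* Put $A=S_1+\dots+S_{N-1}$. For some rational $v>0$ we have
$$\int_MA^{N-1}\wedge\omega>v,\qquad\int_YA^{N-1}=0,\qquad\int_MR\wedge A=0 .$$
Let $\eta>0$ be rational. Choose $n_0$ so that the nef divisor $B=A_{n_0}+\epsilon_{n_0}H$ on $X=X_{n_0}$ satisfies $B^{N-1}\cdot\overline Y<\eta$. Choose a divisor $G$ on $X$ with $G$ and $G+\overline Y$ very ample. Take a rational $\varepsilon>0$ and put $\rho=\varepsilon v/\eta$. If $\varepsilon$ is small, the ample divisor $B'=B+\varepsilon H+\rho G$ still satisfies $B'^{N-1}\cdot\overline Y<\eta$.

Let $m$ be large and divisible. Vanishing to order $\rho m$ along $\overline Y$ imposes on $H^0(X,m(B+\varepsilon H))$ at most
$$\sum_{0\le j<\rho m}h^0\big(\overline Y,\ m(B+\varepsilon H)-j\overline Y\big)\ \le\ \rho m\,h^0(\overline Y,mB')\ \le\ \frac{\varepsilon v\,m^N}{(N-1)!}$$
linear conditions. The first inequality holds because $\rho mG+j\overline Y$ is base-point free.

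Now fix $n\ge n_0$ with $A_n^{N-1}\cdot H>v$. We have $A_n\le B$, with equality on $M$. So $H^0(X_n,m(A_n+\varepsilon H))$ is a subspace of $H^0(X,m(B+\varepsilon H))$, and the inclusion preserves the order of vanishing along $Y$. The dimension of this subspace is asymptotic to $(A_n+\varepsilon H)^Nm^N/N!$, and nefness gives $(A_n+\varepsilon H)^N>N\varepsilon v$. For large $m$ the dimension exceeds the number of conditions.

Hence $A_n+\varepsilon H-\rho\overline Y$ is $\mathbb Q$-linearly equivalent to an effective divisor on $X_n$, where $\overline Y$ now denotes the closure in $X_n$. Intersect with the nef divisors attached to the factors of $R$, and let $n\to\infty$. This gives $\rho\int_YR\le\varepsilon\int_MR\wedge\omega$, that is,
$$\int_YR\le\frac\eta v\int_MR\wedge\omega .$$
Let $\eta\to0$. ∎

*Proof of Theorem 5.1.* If $\delta(J)<|J|$, then $T_J=0$ on $Z_J$ for degree reasons, so $T_I=0$.

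For the converse we use induction on $|I|$. Write $I=\{0,\dots,k\}$, and replace $Z$ by a smooth affine open subset of $Z_I$. Then $N=\dim Z\ge k+1$. The case $k=0$ is (D). Let $k\ge1$. By induction every $T_{\hat\jmath}$ is nonzero. Suppose that $T_I=0$.

*Step 1: a leaf along which the remaining map varies.* Let $\theta_j$ be the pullback of the Fubini–Study form by $f_j:Z\to\mathrm{Rat}_{d_j}\subset\mathbb P^{2d_j+1}$. The form $\sum\theta_j$ is Kähler and $N>k$, so $\theta_j\wedge T_{\hat0}\neq0$ for some $j$. Then $\theta_j\wedge T_{\hat\jmath}\ne0$, by Lemma 5.2 if $j\ne0$. Renumber so that $j=0$.

Lemma 3.1 gives a $\hat0$-leaf $Y$ on which $f_0$ is nonconstant. It also gives a $\hat1$-leaf $Y'$. Choose linear forms $\pi_1,\dots,\pi_{N-k}$ over $\overline{\mathbb Q}$ on the ambient affine space that are local coordinates on both $Y$ and $Y'$. On all leaves $Y_\eta$ sufficiently near $Y$, the map $f_0$ is still nonconstant and the $\pi_l$ are still local coordinates.

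*Step 2: $a_0$ is preperiodic on every periodic nearby leaf $Y_\eta$.* Fix $s\in Y_\eta$. By (3.3), the equations of $Y_\eta$ with indices $1,\dots,i$ define near $s$ an open piece of a closed subvariety $M_i\subset Z$ over $\overline{\mathbb Q}$. It has codimension $i$ and is smooth at $s$. After restricting to an affine neighbourhood of $s$ defined over $\overline{\mathbb Q}$, we obtain a flag of smooth varieties
$$M_0\supset M_1\supset\dots\supset M_k,$$
with $M_0$ open in $Z$.

Let $\beta$ be the product of any $N-k-1$ of the forms $\pi_l^*\omega_{FS}$. Then $\beta|_{Y_\eta}\neq0$. By Lemma 3.2,
$$T_i\wedge\dots\wedge T_k\wedge\beta\ne0\quad\text{on }M_{i-1}\qquad(1\le i\le k).$$
Also $T_i|_{M_i}=0$, since $a_i$ is preperiodic on $M_i$. Starting from $T_I=0$, Lemma 5.3 gives successively
$$T_0\wedge T_{i+1}\wedge\dots\wedge T_k\wedge\beta=0\quad\text{on }M_i\qquad(1\le i\le k).$$

Take $i=k$ and sum over $\beta$. We get $T_0\wedge(\sum_l\pi_l^*\omega_{FS})^{N-k-1}=0$ on $M_k$. The form in parentheses is Kähler on a dense Zariski open subset of $M_k$, so $T_0|_{M_k}=0$. The normalized map $f_0$ is nonconstant on $M_k$. By (D), $a_0$ is persistently preperiodic on $M_k$, and hence on $Y_\eta$.

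*Step 3: contradiction.* Let $L$ be a Lattès map over $\overline{\mathbb Q}$. Adjoin the $N-k$ pairs $(L,\pi_l)$, so that there are $N+1$ pairs in total.

The product $P$ of the new currents is nonzero on $Y$ and on $Y'$, because $\mu_L$ has full support. By Lemma 3.2, $P\wedge T_{\hat0}\neq0$ and $P\wedge T_{\hat1}\ne0$.

The preperiodic points of $L$ are dense in $\mathbb P^1(\mathbb C)$. By Step 2, the parameters at which all $N+1$ marked points are preperiodic are therefore dense in every periodic $Y_\eta$. By Lemma 3.3(2), they are Zariski dense in $Z$. They form a union of subvarieties over $\overline{\mathbb Q}$, so the algebraic ones are also Zariski dense.

Proposition 4.2 now shows that the pairs $0$ and $1$ are related. This contradicts independence. ∎

## 6. Proof of Theorem B

(1) Shrink $Z$ and normalize the pairs. Since $\delta(I)\le\dim Z<|I|$, there is a minimal subset $J\subset I$ with $\delta(J)<|J|$. Write $J=\{0,\dots,k\}$. By minimality, $\delta(J)=k$. Heights are nonnegative, so it suffices to prove the assertion for the pairs indexed by $J$ on the smooth locus of $Z_J$.

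If $k=0$, then $Z_J$ is a point, and a non-preperiodic algebraic point has positive canonical height. If $k\geq1$, minimality and Theorem 5.1 give $T_{J\setminus\{0\}}\ne0$ and $T_{J\setminus\{1\}}\neq0$. If the assertion failed, Proposition 4.2 would show that the pairs $0$ and $1$ are related, contrary to independence.

(2) Spread out the data. We obtain a dominant morphism $\mathcal Z\to V$ of varieties over $\overline{\mathbb Q}$ and independent pairs on $\mathcal Z$, such that the given data form the fibre over a generic point of $V(\mathbb C)$. After shrinking $V$, choose algebraically independent regular functions $\pi_1,\dots,\pi_b$ on it, where $b=\dim V$.

Adjoin the pairs $(z^{q_l}+1,\pi_l)$, where the $q_l$ are distinct primes dividing no $\deg f_i$. These maps are not postcritically finite, and hence are non-exceptional. By (R3) we now have $|I|+b>\dim\mathcal Z$ independent pairs.

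Let $s\in Z(\mathbb C)$ be a parameter at which all $a_i$ are preperiodic. Its closure over $\overline{\mathbb Q}$ in $\mathcal Z$ dominates $V$, and all $a_i$ are preperiodic on this closure. The algebraic points at which all $\pi_l$ are also preperiodic are Zariski dense in it. If such $s$ were dense in $Z$, the points of total height zero would be dense in $\mathcal Z$, contradicting (1). ∎

## 7. Proof of Theorem A

Let $\mathcal C_n\subset(\mathbb P^1)^n$ be the variety of $n$-tuples of distinct points.

**Lemma 7.1.** *Let $k\subset\mathbb C$ be an algebraically closed field, and let $\gamma\in\mathrm{PGL}_2(\mathbb C)$ have transcendence degree $3$ over $k$. Let $x\in\mathcal C_n(\mathbb C)$ and $r=\operatorname{trdeg}_{k(\gamma)}k(\gamma,x)$. Then among the $2n$ entries*
$$x_1,\dots,x_n,\ \gamma x_1,\dots,\gamma x_n$$
*there are $n+r$ that are transcendental and pairwise algebraically independent over $k$.*

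*Proof.* Let $V\subset\mathrm{PGL}_2\times\mathcal C_n$ be the closure of $(\gamma,x)$ over $k$. After renumbering, the projection to $(\gamma,x_1,\dots,x_r)$ is a dominant map $V\to\mathrm{PGL}_2\times(\mathbb P^1)^r$.

Let $E$ be the finite set of entries that lie in $\mathbb P^1(k)$. Any two transcendental entries that are algebraically dependent lie on an irreducible curve in $\mathbb P^1\times\mathbb P^1$ defined over $k$. Let $\Gamma$ be the union of these finitely many curves, omitting the diagonal. Since $\Gamma$ meets the diagonal in a finite set, there is a disc $D$ with
$$D\cap E=\emptyset,\qquad (D\times D)\cap\Gamma=\emptyset.$$

Choose disjoint open discs $D_1,D_2\subset D$. The Möbius maps $\gamma'$ with $\gamma'(\mathbb P^1\setminus D_1)\subset D_2$ form a nonempty open set. For each of them, $D_1$ and $\gamma'^{-1}D_2$ cover $\mathbb P^1$, and so they intersect. By dominance, there is a point $(\gamma',x')\in V(\mathbb C)$ with such a $\gamma'$ and with
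$$x_1',\dots,x_r'\in D_1\cap\gamma'^{-1}D_2.$$

Select the entry $x_i$ if $x'_i\in D_1$, and select the entry $\gamma x_i$ if $\gamma'x_i'\in D_2$. Every index contributes at least one entry, and the first $r$ indices contribute two.

The values of the selected entries at $(\gamma',x')$ are distinct points of $D$. So none lies in $E$, and no two lie on $\Gamma$ or on the diagonal. Every equation over $k$ satisfied by $(\gamma,x)$ also holds at $(\gamma',x')$. The selected entries are therefore transcendental and pairwise algebraically independent over $k$. ∎

Let $X$ be as in the last part of Theorem A. This includes $\mathrm{Rat}_d\times\mathrm{Rat}_e$, which has dimension $2d+2e+2$.

The group $\mathrm{PGL}_2^2$ acts on $X$ with finite stabilizers. Choose a subvariety $S\subset X$ over $\overline{\mathbb Q}$, of dimension $m=\dim X-6$, transverse to an orbit at a smooth point of $X$. Then $\mathrm{PGL}_2^2\times S\to X$ is dominant and generically finite, and $B=m+3$.

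The counts in the theorem are invariant under simultaneous conjugation, and a dominant image of a dense open set contains a dense open set. It therefore suffices to prove the three assertions for the family
$$(f_s,\ \gamma^{-1}g_s\gamma),\qquad(s,\gamma)\in P=S\times\mathrm{PGL}_2 .$$

**Upper bounds.** Put $n=m+4$. Let $E_\varepsilon$ be the set of algebraic points $(s,\gamma,x)\in P\times\mathcal C_n$ such that
$$\hat h_{f_s}(x_i)+\hat h_{g_s}(\gamma x_i)<\varepsilon\quad\text{for all }i .$$
By noetherianity, the Zariski closure of $E_\varepsilon$ is the same closed set $\mathcal Z$ for all small $\varepsilon$. Consequently, for each irreducible component $Z$ of $\mathcal Z$ and every $\varepsilon>0$, the set $E_\varepsilon\cap Z$ is dense in $Z$.

Suppose that some component $Z$ dominates $P$, and write $\dim Z=m+3+r$. Let $(s,\gamma,x)$ be a generic point of $Z$, and let $k$ be the algebraic closure of $\overline{\mathbb Q}(s)$ in $\mathbb C$. The preperiodic points of $f_s$ and $g_s$ are defined over $k$. By (R1), so is every relation between these maps, or between either map and itself.

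By Lemma 7.1, among the pairs $(f,x_i)$ and $(g,\gamma x_i)$ on $Z$ there are $n+r=\dim Z+1$ independent ones. This contradicts Theorem B(1).

Hence some dense open set $U\subset P$, defined over $\overline{\mathbb Q}$, avoids the projection of $\mathcal Z$. This proves (2).

Now let $(s,\gamma,x)$ be a complex point of $P\times\mathcal C_n$ at which every $x_i$ is preperiodic for $f_s$ and every $\gamma x_i$ is preperiodic for $g_s$. The same holds on its closure over $\overline{\mathbb Q}$. The algebraic points of that closure lie in $E_\varepsilon$, so $(s,\gamma,x)\in\mathcal Z$. This proves (1).

**Sharpness.** For $X=\mathrm{Rat}_d\times\mathrm{Rat}_d$, this follows from (1) and [DM1, Corollary 1.6]. In general, put $n=m+3$ and consider the $2n$ pairs $(f,x_i)$ and $(g,\gamma x_i)$ on $P\times\mathcal C_n$. Work at a generic point, with $k$ as above.

Let $J$ be a set of these pairs, and let $t$ be the number of indices $i$ for which both pairs belong to $J$. The marked points in $J$ have transcendence degree $|J|-t+\min(t,3)$ over $k$. Taking $|J|\le2$ and using (R1) shows that the $2n$ pairs are independent.

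The automorphism groups of $f_s$ and $g_s$ are finite. So, given $s$, a normalized pair determines its marked point up to finitely many choices. Thus $\delta(J)\ge|J|$ if $t\le3$. If $t>3$, both maps occur in $J$, and their conjugacy classes determine $s$ up to finitely many choices. Then
$$\delta(J)=m+|J|-t+3\ge|J|,$$
because $t\le n=m+3$.

By Theorem 5.1, the product of the $2n$ bifurcation currents is nonzero on every smooth dense Zariski open subset of $P\times\mathcal C_n$. By Lemma 3.1, each such subset contains a leaf, and hence a nearby periodic leaf. On that leaf all $2n$ marked points are preperiodic. So the parameters with at least $B$ common preperiodic points are Zariski dense in $P$. Together with (1), this proves (3). ∎
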